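# Moment Hierarchy for Optimal Sieve Weights on Prime Tuples

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known bounds on clusters of primes are obtained with sieve weights that are squares. Squares are used because they can be optimized, and it has been unclear how much is lost by ignoring other nonnegative weights. This paper answers that question to leading order for long tuples. We treat a sieve of level $D$ as a finite level of a hierarchy of mixed-moment conditions for independence, and we prove a half-plane bound for characteristic functions that holds in any such hierarchy. Our main result is that no nonnegative weight of level $x^\theta$ has a main term that detects more than $(\theta/2+o(1))\log k$ primes in a $k$-tuple. The Maynard–Tao weights attain this value, so they are asymptotically optimal among all nonnegative weights. We also prove that no choice of weights lowers Selberg's constant $2^kk!$, in the upper bound for prime $k$-tuples, below $(2k/e)^k$. These two constants differ by a factor of at most $e\sqrt k$.

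## 1. Introduction

Let $\mathcal H=\{h_1,\ldots,h_k\}$ be admissible, meaning that it omits a residue class modulo every prime. Sieve methods study the primes among $n+h_1,\ldots,n+h_k$ by averaging over $n$ against a nonnegative weight built from congruences with small moduli. Choosing the weight is a linear program. Its optimal value is poorly understood when $k$ is large; see the discussion of high-dimensional sieves in [12].

### 1.1. Existing Approaches to Sieve Weights

Selberg's approach is to make the weight a square [15]. It bounds the number of prime $k$-tuples by $2^kk!$ times the conjectured asymptotic [7]. Goldston, Pintz and Yıldırım [6] used squares to look for several primes in one tuple, and Soundararajan [16] determined the limit of their family of weights. Maynard [11] and Tao found a larger family of squares, which detects about $(\theta/2)\log k$ primes when the primes have level of distribution $\theta$. The Polymath project [14] proved that this is the limit of that family.

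Much less is known about arbitrary nonnegative weights. The standard obstruction is Selberg's parity phenomenon [8, 14, 15]. It suggests only that the constant $2^kk!$ cannot be lowered below $2^k$, and that a sieve cannot detect more than about $k/2$ primes. This leaves a factor $k!$ undecided in the first problem, and the whole range from $\log k$ to $k/2$ in the second.

The closest work on unrestricted weights in high dimension concerns models in which all primes have the same size, so that the weight is a polynomial in one variable. Brady [2] studied Selberg's model of this kind, and Peled, Yadin and Yehudayoff [13] studied the related problem for bits with limited independence. Ford and Maynard [5] use duality to determine the limits of sieves in a different problem, that of detecting single primes from linear and bilinear information.

### 1.2. Quantitative Measures of a Weight

Let $\mathcal W_D$ be the set of nonzero functions $w:\mathbb Z\to[0,\infty)$ of the form

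$$w(n)=\sum_{d\le D}\ \sum_{a\bmod d}\lambda_{d,a}\mathbf 1\{n\equiv a\bmod d\},\qquad \lambda_{d,a}\in\mathbb R. \tag{1}$$

No bound is placed on the coefficients. Write $\mathbb E$ for the average over $n$ modulo $\operatorname{lcm}(1,\ldots,\lfloor D\rfloor)$. Let $A_i$ be the event that $n+h_i$ has no prime factor $p\le D$.

The main term of $\sum_{x<n\le2x}w(n)$ is $x\,\mathbb Ew$. If the sum is restricted to those $n$ for which $n+h_i$ is prime, its main term is $(x/\log x)\,\mathbb E[w\mid A_i]$. Our first measure is therefore

$$M(\mathcal H,D)=\sup_{w\in\mathcal W_D}\frac{2\sum_{i=1}^k\mathbb E[w\mid A_i]}{\log D\cdot\mathbb Ew}. \tag{2}$$

For $D=x^\theta$, the largest weighted mean number of primes that these main terms can give is $(\theta/2)M(\mathcal H,D)$.

Our second measure is the best constant in a sieve upper bound for prime tuples. Let $\nu_p$ be the number of classes modulo $p$ that $\mathcal H$ occupies, and let $\mathfrak S=\prod_p(1-\nu_p/p)(1-1/p)^{-k}$. Define

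$$C(\mathcal H,D)=\frac{(\log D)^k}{\mathfrak S}\inf\Big\{\mathbb Ew:\ w\in\mathcal W_D,\ w\ge1\text{ on }\textstyle\bigcap_iA_i\Big\}. \tag{3}$$

### 1.3. Technical Challenges with Nonnegativity

For squares, (2) and (3) reduce to questions about quadratic forms. However, a nonnegative polynomial in many variables need not be a sum of squares of half its degree. Even checking that given coefficients define a nonnegative weight is co-NP-hard [3].

There is also a difficulty of scale. The event $\bigcap_iA_i$ has probability of order $(\log D)^{-k}$, and a good weight concentrates on similarly rare events. Estimates must therefore be relative to $\mathbb Ew$, however small that is.

### 1.4. Contributions and Outline

We prove that, with $D\to\infty$ first and then $k\to\infty$,

$$M(\mathcal H,D)=(1+o(1))\log k.$$

We also prove that, for every fixed $\mathcal H$ and $D\to\infty$,

$$(2k/e)^k-o(1)\le C(\mathcal H,D)\le2^kk!+o(1).$$

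The new parts are the upper bound on $M$ (Theorem 4) and the lower bound on $C$ (Theorem 3).

We borrow the language of moment hierarchies from Aswani and Olfat's work on fair statistical decisions [1]. They truncate Kac's moment criterion for independence [9] to a hierarchy of finite systems of mixed-moment conditions. They then measure the strength of each level through characteristic functions. Both steps have analogues for divisibility events. Their analysis bounds a Taylor remainder, which gives an additive error. We instead show that truncation makes a suitable characteristic function bounded and holomorphic in a half-plane, which gives a relative bound.

Section 2 lists the results we quote. Section 3 describes the sieve as a moment problem, and Section 4 proves the half-plane bound. Sections 5 and 6 apply it to (3) and (2), respectively.

## 2. Preliminaries

### 2.1. Notation

We write $[r]=\{1,\ldots,r\}$, and $\gamma$ is Euler's constant. The letter $p$ denotes a prime. For a binary vector $x$ we put $x_T=\prod_{i\in T}x_i$, and $\mathbf 1_0$ is the indicator of the zero vector. Expectation on an auxiliary finite probability space is denoted by $\mathrm E$.

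### 2.2. Bounds from Squares

Maynard's construction [11, Propositions 4.1 and 4.3] gives, for admissible $\mathcal H$ and all sufficiently large $k$,

$$\liminf_{D\to\infty}M(\mathcal H,D)\ge\log k-2\log\log k-2. \tag{4}$$

The factor $2$ in (2) matches his normalization, since the square of a divisor sum of length $\sqrt D$ has level $D$. Selberg's construction [7, Chapter 5] gives, for every admissible $\mathcal H$,

$$\limsup_{D\to\infty}C(\mathcal H,D)\le2^kk!. \tag{5}$$

We use (4) and (5) only to compare our bounds with what is attainable.

### 2.3. Classical Analysis

Mertens' theorem states that $\prod_{p\le y}(1-1/p)\sim e^{-\gamma}/\log y$.

The Phragmén–Lindelöf principle states that a bounded holomorphic function on $\operatorname{Re}z>0$, continuous up to the boundary, is bounded by its supremum on the imaginary axis.

Young's inequality [17] states that $\sum_{n=1}^r\cos(n\phi)/n\ge-1$ for all $r$ and all real $\phi$. The minimum principle for harmonic functions then gives

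$$\operatorname{Re}\sum_{n=1}^r\frac{y^n}{n}\ge-1\qquad(|y|\le1). \tag{6}$$

## 3. Sieve Problems as Moment Problems

Let $X_i$, $i\in I$, be finitely many independent bits with means $g_i\in(0,1)$. Give each bit a cost $t_i>0$, and put $t(T)=\sum_{i\in T}t_i$. A law $\mu$ on $\{0,1\}^I$ satisfies level $s$ of the moment hierarchy if

$$\mathrm E_\mu x_T=\prod_{i\in T}g_i\qquad\text{whenever }t(T)\le s. \tag{7}$$

When $s\ge t(I)$, these conditions are equivalent to independence with the given means. A function has *level at most $s$* if it is a linear combination of the monomials in (7).

**Example 1.** Let $X_p$ indicate that $p$ divides $\prod_i(n+h_i)$. By the Chinese remainder theorem, these bits are independent with means $g_p=\nu_p/p$. Give them costs $t_p=\log p$. Given these bits, the conditional probability of a residue class modulo $d$ depends only on the $X_p$ with $p\mid d$. Hence the conditional expectation of any $w\in\mathcal W_D$ is nonnegative and has level at most $\log D$.

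Linear programming duality gives

$$\max\{\mu(0):\mu\text{ satisfies (7)}\}=\min\{\mathrm Ew:\ w\ge\mathbf 1_0,\ w\text{ has level at most }s\}. \tag{8}$$

This duality is standard in sieve theory [8, 15]. A limitation on all weights is thus a statement about how much dependence a finite level of the hierarchy permits.

## 4. Moment Hierarchy

The argument of Section 6 needs a hierarchy that is not of the form (7). We therefore isolate the properties that we use.

### 4.1. Assumptions

**Assumption 1.** The probability space $\Omega$ is finite, and every point has positive mass. The operator $L$ on real $L^2(\Omega)$ is self-adjoint and positive semidefinite, with $L1=0$. The spaces $\mathcal V_a$ spanned by its eigenfunctions with eigenvalue at most $a$ satisfy

$$u\in\mathcal V_a,\ v\in\mathcal V_b\quad\Longrightarrow\quad uv\in\mathcal V_{a+b}. \tag{9}$$

**Example 2.** For the bits of Section 3, put

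$$e_T(x)=\prod_{i\in T}\frac{g_i-x_i}{1-g_i},\qquad V=\prod_i(1-g_i).$$

The $e_T$ form an orthogonal basis, and

$$\sum_Te_T=\prod_i(1+e_{\{i\}})=\mathbf 1_0/V. \tag{10}$$

Define $Le_T=t(T)e_T$. Then $\mathcal V_s$ is the space of functions of level at most $s$. Property (9) holds because $x_Tx_{T'}=x_{T\cup T'}$.

**Example 3.** Suppose $(\Omega,L)$ satisfies Assumption 1. Then so does the product space $\Omega^k$ with the operator $L_1+\cdots+L_k$, where $L_i$ acts on the $i$th factor. Indeed, tensor products of eigenfunctions form an eigenbasis, and (9) applies in each factor.

For a real function $F$ and a complex number $z$, write $F_z=e^{-zL}F$.

**Assumption 2.** There is a $\delta>0$ such that $|F_z(\omega)|\ge\delta$ for all $\omega\in\Omega$ and all $z$ with $\operatorname{Re}z\ge0$.

### 4.2. Half-Plane Bound

**Theorem 1.** *If Assumptions 1 and 2 hold, then every $w\in\mathcal V_s$ satisfies*

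$$\Big|\mathrm E\Big[w\,\frac{F_{-z}}{F_z}\Big]\Big|\le e^{s\operatorname{Re}z}\,\mathrm E|w|\qquad(\operatorname{Re}z\ge0). \tag{11}$$

*Proof.* The function

$$\Phi(z)=e^{-sz}\,\mathrm E[wF_{-z}/F_z]$$

is holomorphic in a neighborhood of the closed right half-plane. On the imaginary axis we have $F_{-z}=\overline{F_z}$, so $|\Phi|\le\mathrm E|w|$ there. By the Phragmén–Lindelöf principle, it suffices to show that $\Phi$ is bounded on the half-plane by some constant.

Let $Q_a$ be the orthogonal projection onto the eigenspace with eigenvalue $a$. Let $[u]$ denote the operator of multiplication by a function $u$. Consider

$$K_z=e^{zL}[F_z]e^{-zL}=\sum_{a,b,c}e^{-z(a+b-c)}\,Q_c\,[Q_aF]\,Q_b.$$

By (9), the terms with $c>a+b$ vanish. Hence $K_z$ is bounded on the half-plane.

The operator $K_z$ is similar to $[F_z]$, so

$$|\det K_z|=\prod_\omega|F_z(\omega)|\ge\delta^{|\Omega|}.$$

Cramer's rule shows that $K_z^{-1}$ is also bounded on the half-plane.

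Since $e^{zL}$ is symmetric for the bilinear form $\mathrm E[uv]$, we have

$$\Phi(z)=e^{-sz}\,\mathrm E\big[F\cdot e^{zL}(w/F_z)\big]=\mathrm E\big[F\cdot K_z^{-1}e^{z(L-s)}w\big].$$

The vector $e^{z(L-s)}w$ is bounded on the half-plane because $w\in\mathcal V_s$. Therefore $\Phi$ is bounded. ∎

**Remark 1.** Suppose $w$ is a probability density and $F$ is a product over coordinates. For imaginary $z$, the ratio $F_{-z}/F_z$ is a product of phases, one for each coordinate. The expectation in (11) is then a value of the joint characteristic function of these phases under the law with density $w$.

### 4.3. Boundary Derivative

For nonnegative weights, (11) is an equality at $z=0$. We can therefore differentiate there, as in the classical proofs of Bernstein's inequality.

**Proposition 1.** *If Assumptions 1 and 2 hold, then every nonnegative $w\in\mathcal V_s$ satisfies*

$$\mathrm E\Big[w\,\frac{LF}{F}\Big]\le\frac s2\,\mathrm Ew. \tag{12}$$

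*Proof.* For real $z\ge0$, the value $\Phi(z)$ is real and is at most $\mathrm Ew=\Phi(0)$. Hence

$$0\ge\Phi'(0)=-s\,\mathrm Ew+2\,\mathrm E[w\,LF/F].\qquad∎$$

**Remark 2.** In Example 2, suppose that $w=G^2$ with $G\in\mathcal V_{s/2}$. Then (12) holds for every positive $F$, by the ground-state inequality $\mathrm E[G^2LF/F]\le\mathrm E[G\,LG]$; compare [4]. Proposition 1 removes the hypothesis that $w$ is a square, at the price of a stronger hypothesis on $F$. The next example shows that some such price is necessary.

**Example 4.** Take one bit of cost $1$ and mean $g<1/2$. Let $s=1$ and $w(x)=x$. For positive $F$, the left side of (12) equals

$$(1-g)\big(1-F(0)/F(1)\big)\,\mathrm Ew.$$

This exceeds $\mathrm Ew/2$ when $F(0)/F(1)$ is small.

## 5. Near-Optimality of Selberg Weights

### 5.1. General Densities

**Theorem 2.** *In the setting of Section 3, suppose that $g_i\le1/2$ for all $i$. Then every $w$ of level at most $s$ and every $u>0$ satisfy*

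$$\mathrm E|w|\ge|w(0)|\,e^{-us/2}\prod_i\Big(1+\frac{g_i}{1-g_i}e^{-ut_i}\Big)^{-1}. \tag{13}$$

*Proof.* Use Example 2 with $F=e^{-uL/2}(\mathbf 1_0/V)$. By (10),

$$F_z=\prod_i\big(1+e^{-(z+u/2)t_i}e_{\{i\}}\big).$$

The function $e_{\{i\}}$ takes the values $g_i/(1-g_i)$ and $-1$, so its modulus is at most $1$. Assumption 2 therefore holds with $\delta=\prod_i(1-e^{-ut_i/2})$.

At $z=u/2$ we have $F_{-z}=\mathbf 1_0/V$. Thus (11) reads

$$|w(0)|/F_{u/2}(0)\le e^{us/2}\,\mathrm E|w|,$$

which is (13). ∎

**Remark 3.** Put $G=\sum_{t(T)\le s/2}e_T(0)$. Selberg's weight is $(G^{-1}\sum_{t(T)\le s/2}e_T)^2$, and its mean is $1/G$. Rankin's trick bounds $G$ above by

$$G^*=\inf_{u>0}e^{us/2}\prod_i\Big(1+\frac{g_i}{1-g_i}e^{-ut_i}\Big).$$

Theorem 2 places the common value in (8) between $1/G^*$ and $1/G$. So at every level and in every dimension, the most that can be gained over Selberg's sieve is the factor lost in Rankin's trick.

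### 5.2. Prime Tuples

**Theorem 3.** *For every admissible $\mathcal H$ of size $k$,*

$$(2k/e)^k\le\liminf_{D\to\infty}C(\mathcal H,D)\le\limsup_{D\to\infty}C(\mathcal H,D)\le2^kk!\le e\sqrt k\,(2k/e)^k.$$

*Proof.* By (5) and Stirling's bound, only the first inequality needs proof. Let $w$ be feasible in (3), and use the bits of Example 1. Condition on $X_p=0$ for all $p\le2k$. Let $v$ be the resulting conditional expectation of $w$ given the bits with $2k<p\le D$.

The function $v$ is nonnegative and has level at most $\log D$. Moreover,

$$v(0)\ge1,\qquad \mathbb Ew\ge\mathrm Ev\cdot\prod_{p\le2k}(1-g_p).$$

Apply Theorem 2 with $u=2k/\log D$. Extending the product to the primes above $D$ only weakens the bound, so

$$\mathbb Ew\ge e^{-k}Z(u),\qquad Z(u)=\prod_{p\le2k}(1-g_p)\prod_{p>2k}\Big(1+\frac{\nu_p\,p^{-u}}{p-\nu_p}\Big)^{-1}.$$

For all large $p$ we have $\nu_p=k$. The Euler factor of $Z(u)\zeta(1+u)^k$ at such a prime is $1+O_k(p^{-2})$, uniformly for $u>0$. As $u\to0$, the factor at each prime tends to $(1-g_p)(1-1/p)^{-k}$.

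Consequently $Z(u)\sim\mathfrak S\,u^k$, and

$$\mathbb Ew\ge(1-o(1))\,\mathfrak S\,(2k/e)^k(\log D)^{-k}$$

uniformly in $w$. ∎

## 6. Optimality of Maynard–Tao Weights

We will apply Proposition 1 with a product function $F$ for which $LF/F$ counts the shifts that survive the sieve. The difficulty is to verify Assumption 2. We first group the primes into finitely many classes. We then discard the information about each shift beyond the first block of classes in which it has a prime factor.

Fix integers $R\ge2$ and $J\ge1$, and put $\tau_j=R^{j-J}$ for $0\le j\le J$. Consider independent bits

$$X_{i,j,m},\qquad i\in[k],\quad0\le j<J,\quad m\in[R-1],$$

where $X_{i,j,m}$ has mean $1/(m+1)$ and cost $m\tau_j$. Let $N$ be the number of indices $i$ all of whose bits vanish. Define

$$\Lambda=\max\{\mathrm E[vN]:\ v\ge0,\ \mathrm Ev=1,\ v\text{ has level at most }1\}. \tag{14}$$

### 6.1. Reduction to Finitely Many Bits

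Grouping primes by size goes back to Selberg [15]; see also [3]. Some care is needed here because the coefficients in (1) are unrestricted.

**Proposition 2.** *For fixed $\mathcal H$, $R$ and $J$, we have $\limsup_{D\to\infty}M(\mathcal H,D)\le2e^\gamma\Lambda$.*

*Proof.* Let $\mathcal P$ be the set of primes in $(D^{\tau_0},D]$. For large $D$, each of them exceeds $2k$ and the diameter of $\mathcal H$. Put

$$S(n)=\{(p,i):p\in\mathcal P,\ p\mid n+h_i\}.$$

Each prime $p$ contributes a given pair $(p,i)$ with probability $1/p$, and it contributes no pair with probability $1-k/p$. Different primes contribute independently. Call a set $T$ of pairs *proper* if its primes are distinct, and let $q(T)$ be their product.

Take $w\in\mathcal W_D$ with $\mathbb Ew=1$, and put $\bar w(S)=\mathbb E[w\mid S(n)=S]$. The conditional probability of a class modulo $d$ depends only on the pairs with $p\mid d$. Therefore

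$$\bar w(S)=\sum_{T\text{ proper},\ q(T)\le D}\lambda_T\mathbf 1\{T\subseteq S\}.$$

Möbius inversion gives $\lambda_T=\sum_{S\subseteq T}(-1)^{|T\setminus S|}\bar w(S)$. We also know that $\bar w\ge0$, and that a proper set $S$ has probability at least $q(S)^{-1}\prod_{p\in\mathcal P}(1-k/p)$. Hence

$$\sum_T\frac{|\lambda_T|}{q(T)}\le\prod_{p\in\mathcal P}\Big(1+\frac kp\Big)\sum_S\frac{\bar w(S)}{q(S)}\le\prod_{p\in\mathcal P}\frac{1+k/p}{1-k/p}=O_{k,\tau_0}(1). \tag{15}$$

Let $Y_{i,j,m}$ indicate that $n+h_i$ has a prime factor in the class $(D^{m\tau_j},D^{(m+1)\tau_j}]$. These classes partition $\mathcal P$. Let $B(T)$ be the set of triples $(i,j,m)$ such that $T$ contains a pair $(p,i)$ with $p$ in class $(j,m)$. If $q(T)\le D$, then $|T|\le1/\tau_0$ and $B(T)$ has cost at most $1$.

Condition on $T\subseteq S(n)$. The classes remain independent, and the bits in $B(T)$ equal $1$. Any $r$ other bits from class $(j,m)$ vanish together with probability

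$$\prod_{\substack{p\text{ in the class}\\p\nmid q(T)}}(1-r/p)=\Big(\frac m{m+1}\Big)^r+o(1),$$

by Mertens' theorem, uniformly in $T$. By inclusion–exclusion, the conditional law of $Y$ is within $o(1)$ of the law of $X$ given $X_{B(T)}=1$.

Combining this with (15), we obtain

$$v_D(x):=\frac{\mathbb E[w\mathbf 1\{Y=x\}]}{\Pr(X=x)}=\sum_T\frac{\lambda_T}{q(T)}\cdot\frac{x_{B(T)}}{\mathrm EX_{B(T)}}+o(1),$$

uniformly in $w$ and $x$. The sum on the right has level at most $1$.

The functions $v_D$ are probability densities on a fixed finite space, so they lie in a compact set. The functions of level at most $1$ form a closed subspace. Hence, for any choice of weights, every cluster point of $v_D$ as $D\to\infty$ is feasible in (14).

On $A_i$, all the bits $Y_{i,j,m}$ vanish. It follows that

$$\sum_i\mathbb E[w\mathbf 1_{A_i}]\le\mathrm E[v_DN]\le\Lambda+o(1),$$

uniformly in $w$. Since $\Pr(A_i)\sim e^{-\gamma}/\log D$, the claim follows from (2). ∎

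### 6.2. Stopped Hierarchy

We now consider one index $i$ and omit it from the notation. Call $X_j=(X_{j,m})_{m\in[R-1]}$ the $j$th *window*. The windows are independent and identically distributed, and each is zero with probability $\prod_m m/(m+1)=1/R$.

For $T\subseteq[R-1]$, let $e_T$ be the function of a window defined in Example 2. Then

$$|e_T|\le1,\qquad e_T(0)=\prod_{m\in T}\frac1m,\qquad\sum_Te_T=R\,\mathbf 1_0. \tag{16}$$

Put $\rho_j=\mathbf 1\{X_0=\cdots=X_{j-1}=0\}$, with $\rho_0=1$. The *record* $\omega$ is the pair $(j,X_j)$ for the first nonzero window. If all windows vanish, we write $\omega=0$. Let $\Omega$ be the space of records with its induced law.

The functions

$$1\qquad\text{and}\qquad\psi_{j,T}=\rho_j\,e_T(X_j)\quad(0\le j<J,\ T\ne\emptyset)$$

depend only on the record. They are nonzero and mutually orthogonal, by the independence of the windows. Their number is $1+J(2^{R-1}-1)=|\Omega|$, so they form a basis of $L^2(\Omega)$. Define

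$$c(T)=\min\Big\{\sum_{m\in T}m,\ R\Big\},\qquad L1=0,\qquad L\psi_{j,T}=\tau_j\,c(T)\,\psi_{j,T}. \tag{17}$$

The cap at $R$ ensures that no eigenvalue from one window exceeds an eigenvalue from the next.

**Proposition 3.** *The pair $(\Omega,L)$ satisfies Assumption 1. Moreover, if a set $B$ of bits has cost $t(B)$, then $\mathrm E[X_B\mid\omega]\in\mathcal V_{t(B)}$.*

*Proof.* The function $\rho_j$ is orthogonal to every $\psi_{j',T}$ with $j'\ge j$. The remaining basis functions have eigenvalue at most $\tau_j$, because $c(T)\le R$. Thus $\rho_j\in\mathcal V_{\tau_j}$.

It suffices to check (9) on nonconstant basis functions. If $j<j'$, then

$$\psi_{j,T}\,\psi_{j',T'}=e_T(0)\,\psi_{j',T'},$$

and (9) is immediate. If $j=j'$, the product is a linear combination of $\rho_j$ and the functions $\psi_{j,U}$ with $\emptyset\ne U\subseteq T\cup T'$. Both $1$ and $c(U)$ are at most $c(T)+c(T')$, so (9) holds in this case too.

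For the second claim, suppose that $m\in T$ and $(j,m)\notin B$. In the product $X_B\psi_{j,T}$, the bit $X_{j,m}$ occurs only through a factor of mean zero. Hence $\mathrm E[X_B\psi_{j,T}]=0$. So $\psi_{j,T}$ can occur in the expansion of $\mathrm E[X_B\mid\omega]$ only if $\{j\}\times T\subseteq B$. In that case $\tau_jc(T)\le t(B)$. ∎

### 6.3. Zero-Free Trial Function

The function constructed next has coefficients inversely proportional to cost. This choice is modeled on the reciprocal profiles used in [11, 14].

**Proposition 4.** *There is a real function $f$ on $\Omega$ such that*

$$Lf=\rho_J-\tau_0,\qquad\operatorname{Re}f_z\ge1\quad(\operatorname{Re}z\ge0),$$

*and*

$$f(0)=e^{-\gamma}J\log R+O(J+2^R).$$

*The implied constant is absolute.*

*Proof.* For $\operatorname{Re}z\ge0$, define a function of one window by

$$U_z=\sum_{T\ne\emptyset}\frac{e^{-zc(T)}}{c(T)}\,e_T.$$

By (16), we have $|U_z|\le2^R$. We need a more precise estimate at the zero window.

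Let $a_n$ be the coefficient of $y^n$ in $\prod_{m\ge1}(1+y^m/m)$. Separating the sets with $c(T)=R$ and using (16) gives

$$U_z(0)=\sum_{n=1}^{R-1}\frac{a_n}{n}e^{-nz}+\eta\,e^{-Rz},\qquad0\le\eta\le1. \tag{18}$$

Lehmer [10] showed that $a_n\to e^{-\gamma}$. To obtain a rate, write

$$\sum_na_ny^n=\frac{P(y)}{1-y},\qquad P(y)=\prod_{m\ge1}(1+y^m/m)\,e^{-y^m/m}=\sum_nb_ny^n.$$

The norm $\sum_n(1+n)^{1/2}|b_n|$ on power series is submultiplicative. In this norm, the $m$th factor of $P$ differs from $1$ by

$$\sum_{r\ge2}\frac{r-1}{r!}\,m^{-r}(1+rm)^{1/2}=O(m^{-3/2}).$$

The product therefore converges in this norm. Since $P(1)=\prod_m(1+1/m)e^{-1/m}=e^{-\gamma}$, we get

$$a_n=\sum_{l\le n}b_l=e^{-\gamma}+O(n^{-1/2}).$$

Substitution in (18) gives, uniformly in $R$ and in $\operatorname{Re}z\ge0$,

$$U_z(0)=e^{-\gamma}\sum_{n=1}^{R-1}\frac{e^{-nz}}n+O(1).$$

By (6), there is an absolute constant $C_0\ge0$ such that

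$$\operatorname{Re}U_z(0)\ge-C_0,\qquad U_0(0)=e^{-\gamma}\log R+O(1). \tag{19}$$

Now set

$$f=K+\sum_{j<J}\rho_jU_0(X_j),\qquad K=C_0J+2^R+1.$$

By (16) and (17),

$$Lf=\sum_{j<J}\tau_j\rho_j\big(R\,\mathbf 1\{X_j=0\}-1\big)=\sum_{j<J}(\tau_{j+1}\rho_{j+1}-\tau_j\rho_j)=\rho_J-\tau_0.$$

We also have

$$f_z=K+\sum_{j<J}\rho_jU_{\tau_jz}(X_j).$$

At most one index $j$ has both $\rho_j=1$ and $X_j\ne0$, and its term has modulus at most $2^R$. Every other term has real part at least $-C_0$, by (19). Hence $\operatorname{Re}f_z\ge1$.

Finally, $f(0)=K+JU_0(0)$, and (19) gives the stated estimate. ∎

### 6.4. Asymptotic Optimality

**Theorem 4.** *There are absolute constants $C_1$ and $k_0$ such that every admissible $\mathcal H$ of size $k\ge k_0$ satisfies*

$$\log k-2\log\log k-2\le\liminf_{D\to\infty}M(\mathcal H,D)\le\limsup_{D\to\infty}M(\mathcal H,D)\le\Big(1+\frac{C_1}{\log\log\log k}\Big)\log k.$$

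*Proof.* The lower bound is (4). For the upper bound, let $v$ attain the maximum in (14). Let $\omega_1,\ldots,\omega_k$ be the records of the $k$ indices, and put

$$\tilde v=\mathrm E[v\mid\omega_1,\ldots,\omega_k].$$

Give $\Omega^k$ the product hierarchy of Example 3. The conditional expectation of a monomial factors over the $k$ indices, so Proposition 3 shows that $\tilde v\in\mathcal V_1$. We also have $\tilde v\ge0$ and $\mathrm E\tilde v=1$. Since $N=\sum_i\rho_J(\omega_i)$ is a function of the records, $\mathrm E[\tilde vN]=\Lambda$.

Take $F=\prod_if(\omega_i)$, with $f$ from Proposition 4. Then $F_z=\prod_if_z(\omega_i)$, so Assumption 2 holds with $\delta=1$. Because $f\ge1$ and $\rho_J$ is the indicator of the record $0$,

$$\frac{LF}{F}=\sum_{i=1}^k\frac{\rho_J(\omega_i)-\tau_0}{f(\omega_i)}\ge\frac N{f(0)}-k\tau_0.$$

Proposition 1 with $s=1$ gives $\Lambda\le f(0)(1/2+k\tau_0)$. Propositions 2 and 4 now yield

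$$\limsup_{D\to\infty}M(\mathcal H,D)\le\big(J\log R+O(J+2^R)\big)\big(1+2kR^{-J}\big). \tag{20}$$

Choose

$$R=\big\lfloor\tfrac12\log_2(\log k)\big\rfloor,\qquad J=\Big\lceil\frac{\log(k\log k)}{\log R}\Big\rceil,$$

where $\log_2$ is the logarithm to base $2$. For large $k$ we have $R\ge2$, and

$$2^R\le\sqrt{\log k},\qquad kR^{-J}\le\frac1{\log k},$$

$$J\log R=\log k+O(\log\log k),\qquad J=O\Big(\frac{\log k}{\log\log\log k}\Big).$$

Substituting these estimates in (20) completes the proof. ∎

**Remark 4.** Let $p_n$ be the $n$th prime. The method of [6, 11] bounds $\liminf_n(p_{n+m}-p_n)$ by the diameter of $\mathcal H$ once the weighted mean number of primes exceeds $m$. Theorem 4 shows that, for weights of level $x^\theta$, this requires

$$k\ge\exp\big((2/\theta-o(1))\,m\big).$$

By (4), $k=\exp((2/\theta+o(1))m)$ suffices, and admissible sets of diameter $O(k\log k)$ exist. Hence the best bound available from these weights is $\exp((4+o(1))m)$ at the Bombieri–Vinogradov level $\theta=1/2$. Under the Elliott–Halberstam conjecture it is $\exp((2+o(1))m)$.

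**Remark 5.** Some variants in [14] use a weight of larger level and replace its sums over primes by lower bounds. Theorem 4 applies to these variants with the level of the weight itself. If that level is at most $x$, they detect at most $(1/2+o(1))\log k$ primes.

## 7. Conclusion

We viewed sieve weights as test functions for a finite level of a moment hierarchy, and we proved a half-plane bound that applies to all of them. It shows that the Maynard–Tao weights detect asymptotically as many primes as any nonnegative weight of the same level. It also shows that Selberg's upper bound for prime $k$-tuples is optimal to within a factor $e\sqrt k$.

These results concern weights of the form (1) that are nonnegative on all integers. They do not restrict arguments that use bilinear information, or weights that are nonnegative only on the interval being sifted. Within our setting, it remains open whether $2^kk!$ is the exact optimal constant for $k\ge2$, and whether the error term in Theorem 4 can be reduced to $O(1)$.
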